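\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\p{\mathbb P}
\def\Qb{\overline{\mathbb Q}}
\def\Mand{\mathbf M}
\def\hc{\hat h_{\mathrm{crit}}}
\def\OO{\mathcal O}

\title[Lehmer bounds in moduli space]{Lehmer bounds for the critical height and Galois orbits of postcritically finite polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a polynomial bound in Lehmer's problem for the Mandelbrot set: if $c$ has degree $D$ over $\Q$ and $z^2+c$ is not postcritically finite, then its critical height is at least $(2D)^{-C}$. The same holds along every curve in the moduli space of polynomials of prime power degree, or of quadratic rational maps. On the whole of these moduli spaces we obtain a quasi-polynomial bound.

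In prime power degree, the method also shows that centers of hyperbolic components with pairwise coprime periods have exponentially large Galois orbits. As an application, each Galois orbit of parametric preimages in the unicritical family equidistributes exponentially fast.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rational map is \emph{postcritically finite} when each of its critical points is preperiodic. In the moduli space $\mathcal P_d$ of degree $d$ polynomials, such maps equidistribute towards the bifurcation measure. Favre and Gauthier \cite{FG} proved this by arithmetic means. Gauthier and Vigny \cite{GV} then obtained an exponential speed for the centers of hyperbolic components with given periods, and this was extended to rational maps in \cite{GOV}. These rates concern the set of \emph{all} solutions of a system of critical orbit relations. They give no information on a single Galois orbit.

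Individual Galois orbits are governed by Silverman's \emph{critical height} \cite{Si2},
\[\hc(f):=\sum_{c\ \text{critical}}\hat h_f(c),\]
where $\hat h_f$ is the canonical height and multiplicities are counted. It vanishes exactly on postcritically finite maps. Its large values were described by Ingram \cite{In1,In2}, and generic sequences of small critical height equidistribute \cite{FG,YZ}. A quantitative theory has to answer two further questions. How small can a \emph{positive} critical height be, in terms of the degree of the field of definition? How small can the Galois orbit of a postcritically finite map be? The first question is Lehmer's problem in moduli space, and it is our main subject.

\medskip

We begin with the unicritical family $p_c(z):=z^d+c$. Let $\Mand_d$ be its connectedness locus, with Green function $g_{\Mand_d}$ and harmonic measure $\mu_{\Mand_d}$, and set
\[h_{\Mand_d}(c):=\hat h_{p_c}(c)=\tfrac{d}{d-1}\,\hc(p_c).\]
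For an algebraic integer $c$, this is the mean of $g_{\Mand_d}$ over the conjugates of $c$. It is thus the usual height, with $\Mand_d$ in place of the unit disk.

\begin{Theorem}\label{tm:mandel}
Let $d$ be a prime power. There is $C>0$, depending only on $d$, such that the following holds for every $c\in\Qb$ of degree $D$.
\begin{enumerate}
\item Either $p_c$ is postcritically finite, or $h_{\Mand_d}(c)\geq(2D)^{-C}$.
\item If $c$ is an algebraic integer and $n\geq C\log 2D$, then $p_c$ is postcritically finite if and only if $|p_{c'}^n(0)|\leq2$ for all complex conjugates $c'$ of $c$.
\end{enumerate}
\end{Theorem}

The first bound has the correct shape. Indeed, the solutions of $p_c^n(0)=3$ have degree at most $d^{n-1}$ and positive height $O(d^{-n})$.

The closest earlier results concern the dynamical Lehmer conjecture \cite[Conjecture 3.25]{Si1}, in which the map is fixed and the point varies. Habegger and Schmidt \cite{HS1} proved a bound of order $D^{-2}$ for certain postcritically finite polynomials; see also \cite{HS2,Hao}. Mello \cite{Me} recently obtained $D^{-1-o(1)}$ for each fixed monic integral polynomial congruent to $z^d+c$ modulo $p$, where $d$ is a power of $p$. In these results the constants depend on the map and on its field of definition. In Theorem~\ref{tm:mandel} the map is the variable and the point is rational, so they do not apply. Counting small points in a given field, as in \cite{Ba}, loses at least an exponential in $D$. For abelian extensions of a fixed number field, Zhang \cite{Zh} proved that positive critical heights on $\mathcal P_d$ stay away from zero. For arbitrary fields we know of no earlier subexponential bound, even for $z^2+c$.

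\subsection*{Statement of the main results}
Let $\mathcal M_2$ be the moduli space of quadratic rational maps. Theorem~\ref{tm:mandel} follows from the case $m=1$ of our main result.

\begin{Theorem}\label{tm:main}
Let $V$ be a subvariety of dimension $m\geq1$, defined over $\Qb$, either of $\mathcal P_d$ with $d$ a prime power, or of $\mathcal M_2$. There is $C>0$ such that, if a point $[f]\in V$ is defined over a number field of degree $D$ and is not postcritically finite, then
\[\hc(f)\geq\exp\big(-C(\log 2D)^{m!}\big).\]
\end{Theorem}

In particular, the bound is polynomial on every curve. It is $(2D)^{-C\log 2D}$ for all cubic polynomials and for all quadratic rational maps.

Our second result concerns the parameters whose distribution is studied in \cite{GV}. Given positive integers $n_0,\dots,n_{d-2}$, set $q_0:=n_0$ and
\[q_i:=\operatorname{lcm}(n_0,\dots,n_i)/\operatorname{lcm}(n_0,\dots,n_{i-1}),\qquad 1\leq i\leq d-2.\]
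When the $n_i$ are pairwise coprime, $q_i=n_i$.

\begin{Theorem}\label{tm:galois}
Let $d\geq3$ be a prime power. There is $C>0$, depending only on $d$, with the following property. If the finite critical points of a degree $d$ polynomial $f$ are periodic with exact periods $n_0,\dots,n_{d-2}$, and $[f]$ is defined over a number field of degree $D$, then
\[2D\geq\exp\big(C^{-1}\min_i q_i\big).\]
\end{Theorem}

There are $O(d^{n_0+\dots+n_{d-2}})$ such classes. So for coprime periods of comparable sizes, the theorem is optimal up to the value of $C$. For comparison, the residue degrees at the prime dividing $d$ only give a bound of order $\operatorname{lcm}(n_0,\dots,n_{d-2})$.

Finally, it is shown in \cite[\S 8]{GV} that the solutions of $p_c^n(0)=z$, taken all together, equidistribute for every $z\in\C$. For algebraic $z$, Theorem~\ref{tm:mandel} gives a rate for each Galois orbit separately.

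\begin{Corollary}\label{cor:preim}
Let $d$ be a prime power and $z\in\Qb$. There is $C>0$ such that, if $n\geq1$, $p_c^n(0)=z$ and $p_c$ is not postcritically finite, then $c$ has degree $D\geq C^{-1}e^{n/C}$ and
\[\Big|\frac1D\sum_{c'}\varphi(c')-\int\varphi\,\mu_{\Mand_d}\Big|\leq Ce^{-n/C}\|\varphi\|_{\mathcal C^1}\]
for all $\varphi\in\mathcal C^1_c(\C)$, where $c'$ runs over the conjugates of $c$.
\end{Corollary}

The proofs have two ingredients. The first is $p$-adic. A map of small critical height is close to $z^d$ at many places above $p$. For polynomials this goes back to Epstein \cite{Ep}; for quadratic rational maps we deduce it from the positivity of the complex Lyapunov exponent. As in Dobrowolski's work \cite{Do} and in \cite{Me}, iteration then agrees with Frobenius on residues. However, Frobenius now moves the map as well, so Galois conjugates of the iterates do not approach one another. Instead, they approach at most $D$ analytic graphs over a polydisk in parameter space, \emph{however long the orbit is}. The determinant method \cite{BP,HB} turns this into an upper bound for a Hilbert function (Proposition~\ref{prop:rank}). We use about $\log D$ consecutive iterates as separate variables, each with bounded degree, which keeps all losses of order $\log D$.

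The second ingredient is a matching lower bound for the Hilbert functions of subvarieties through the orbit (Proposition~\ref{prop:degree}). It uses interpolation in the spirit of \cite{CP,AV}. A descent on the dimension, modelled on zero estimates for group varieties \cite{Ph}, then shows that the orbit cannot keep bounded height for long.

\subsection*{Perspectives}
The full analogue of Lehmer's conjecture would be $\hc(f)\geq C^{-1}D^{-1}$. We do not reach it, and we have not tried to optimize our constants. We also say nothing about degrees that are not prime powers, where the link with Frobenius is lost. Finally, Theorem~\ref{tm:galois} is empty when two periods are equal. Treating that case by our method would require lower bounds for the degrees of arbitrary subvarieties of dynatomic varieties.

\subsection*{Structure of the article}
Section~\ref{sec:back} collects known facts. The two key estimates are proved in Section~\ref{sec:prelim}. In Section~\ref{sec:family} we deduce a Lehmer bound in which both the map and the point vary. Theorems~\ref{tm:mandel} and~\ref{tm:main} are proved in Section~\ref{sec:crit}, Theorem~\ref{tm:galois} in Section~\ref{sec:galois}, and Corollary~\ref{cor:preim} in Section~\ref{sec:preim}.

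\section{Background material}\label{sec:back}

\subsection{Heights}
Let $K$ be a number field of degree $D$. For a place $v$ of $\Q$, let $E_v(K)$ be the set of the $D$ embeddings of $K$ in $\Qb_v$, where $\Qb_\infty=\C$. We write $\|\cdot\|$ for the maximum norm and
\[h(x):=\frac1D\sum_v\sum_{\iota\in E_v(K)}\log^+\|\iota x\|,\qquad x\in K^k.\]
For a rational map $f$ of degree $d\geq2$, the canonical height $\hat h_f=\lim d^{-n}h\circ f^n$ satisfies $\hat h_f\circ f=d\,\hat h_f$, and it vanishes exactly on preperiodic points. If $h(f)$ is the height of the coefficients of $f$, then
\begin{equation}\label{eq:CS}
|\hat h_f-h|\leq C(d)\,(1+h(f)).
\end{equation}
If $f$ is a polynomial, $\hat h_f(z)$ is given by the formula defining $h(z)$, with $\log^+|\iota z|$ replaced by the escape rate $\lim d^{-n}\log^+|\iota f^n(z)|$. See \cite{CS} and \cite[Chapters 3 and 5]{Si1}.

\begin{theorem}[Ingram \cite{In1,In2}]\label{tm:ingram}
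In $\mathcal P_d(\Qb)$ and in $\mathcal M_2(\Qb)$, the set $\{\hc\leq1\}$ has bounded Weil height.
\end{theorem}

Concretely, the coefficients of a monic centered representative have bounded height in the first case, and the fixed point multipliers have bounded height in the second.

\subsection{A specific family}\label{sec:fam}
From now on, $d$ is a power of a prime $p$ and $N:=2d-1$. For $t=(a_0,\dots,a_{d-1},b_1,\dots,b_{d-1})\in\A^N$, set
\[f_t(u):=\frac{A_t(u)}{B_t(u)}:=\frac{u^d+a_{d-1}u^{d-1}+\dots+a_0}{b_{d-1}u^{d-1}+\dots+b_1u+1},\qquad F(t,u):=(t,f_t(u)).\]
For an integer $\delta\geq0$, let $U_\delta\subset\A^N\times\A^1$ be the open set where $\operatorname{Res}(A_t,B_t)\neq0$ and $f_t^i(u)\neq\infty$ for all $i\leq\delta$. The map
\[\varepsilon_\delta(t,u):=\big(t,u,f_t(u),\dots,f_t^\delta(u)\big)\]
is an isomorphism from $U_\delta$ onto an open subset of the subvariety of $\A^{N+\delta+1}$ given, in coordinates $(T,X_0,\dots,X_\delta)$, by
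\begin{equation}\label{eq:chain}
X_{i+1}B_T(X_i)=A_T(X_i),\qquad 0\leq i<\delta.
\end{equation}
Let $\mathcal V(\delta,e)\subset\Q[T,X_0,\dots,X_\delta]$ be the space of polynomials of total degree at most $e\delta$ in $T$ and of degree at most $e$ in each $X_i$. Through $\varepsilon_\delta$, we view its elements as functions on $U_\delta$.

For $\delta\geq1$, the space $\mathcal V(\delta,1)$ defines a Segre--Veronese embedding of $\p^N\times(\p^1)^{\delta+1}$. Forms of degree $e$ in this embedding correspond to $\mathcal V(\delta,e)$. If $Y\subset\A^N\times\A^1$ has pure dimension and all its components meet $U_\delta$, we let $\deg_\delta Y$ be the degree of the closure of $\varepsilon_\delta(Y\cap U_\delta)$ in this embedding.

\subsection{Algebraic tools}

\begin{lemma}\label{lm:bezout}
Let $W$ be a projective variety of pure dimension $s$ over an algebraically closed field.
\begin{enumerate}
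\item The degrees of the components of a linear section of $W$ add up to at most $\deg W$. So do the multiplicities of the isolated points of a section by $s$ hyperplanes.
\item Forms of degree $e$ span on $W$ a space of dimension at most $(e+1)^s\deg W$.
\end{enumerate}
\end{lemma}

The first part is the refined B\'ezout theorem \cite[\S12.3]{Fu}. The second follows from Chardin's bound $\binom{e+s}{s}\deg W$, see \cite{Ch}. The next lemma is classical (compare \cite{CP}). We prove it because we need to control partial degrees.

\begin{lemma}\label{lm:interp}
Let $Z$ be a finite set of isolated common zeros of $G_1,\dots,G_k\in\C[x_1,\dots,x_k]$. Every function on $Z$ is the restriction of a polynomial whose degree in any group of variables is at most the sum of the degrees of the $G_i$ in that group.
\end{lemma}

\begin{proof}
Taking divided differences in one variable at a time, write
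\[G_i(y)-G_i(x)=\sum_jg_{ij}(x,y)(y_j-x_j),\]
and set $\Delta:=\det(g_{ij})$. For $a\in Z$, consider the local residue
\[\Lambda_a(x):=\operatorname{Res}_{y=a}\frac{\Delta(x,y)\,dy_1\wedge\dots\wedge dy_k}{G_1(y)\cdots G_k(y)}.\]
This is a polynomial satisfying the required degree bounds. The transformation law for residues \cite[Chapter 5, \S1]{GH} gives $\Lambda_a(a)=1$. If $b\in Z\setminus\{a\}$, Cramer's rule puts each $(y_j-b_j)\Delta(b,y)$ in the ideal $(G_1,\dots,G_k)$. Some $y_j-b_j$ is invertible at $a$, so $\Lambda_a(b)=0$.
\end{proof}

\section{Preliminary results}\label{sec:prelim}

Fix a closed subvariety $S\subset\A^N$ defined over $\Q$, an integer $m\geq\max\{1,\dim S\}$, and real numbers $H\geq1$ and $0<\eta\leq1$. Constants in this section depend only on $d,S,m,H,\eta$. We set $\rho:=p^{-\eta}$ and $\theta:=3d+1$, and we let $\OO$ be the valuation ring of $\Qb_p$.

Let $K$ be a number field of degree $D$, let $t\in S(K)$ with $h(t)\leq H$, and let $z\in K$. Call $\iota\in E_p(K)$ \emph{good} if $\|\iota t\|\leq\rho$ and $|\iota z|\leq1$. We assume that
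\begin{equation}\label{eq:good}
\text{at least $\eta D$ embeddings are good.}
\end{equation}
For good $\iota$, the map $f_{\iota t}$ reduces to $u^d$ and preserves $\OO$. Hence $f_t$ has degree $d$, the points $z_j:=f_t^j(z)$ are finite, and $x_j:=(t,z_j)$ lies in every $U_\delta$.

Let $R\subset\overline{\mathbb F}_p$ be the set of residues of $\iota z$ for good $\iota$, and let $M:=\#R\leq D$. The set of good embeddings is stable under $\operatorname{Gal}(\Qb_p/\Q_p)$, so $\xi\mapsto\xi^d$ permutes $R$. Therefore
\begin{equation}\label{eq:residues}
\text{for every $j$, the set of residues of $\iota z_j$ for good $\iota$ is exactly $R$.}
\end{equation}
For a finite nonempty set $J$ of nonnegative integers, we define
\begin{align*}
I(\delta,e,J)&:=\{P\in\mathcal V(\delta,e)\ ;\ P(x_j)=0\text{ for all }j\in J\},\\
r(\delta,e,J)&:=\dim_\Q\mathcal V(\delta,e)/I(\delta,e,J).
\end{align*}

\subsection{A $p$-adic rank estimate}
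The important feature of the next bound is that it does not depend on the size of $J$.

\begin{proposition}\label{prop:rank}
There is $C_1\geq1$ with the following property. Let $\delta\geq1$, and assume that
\begin{equation}\label{eq:adm}
\min J\geq\log_2D+C_1\delta,\qquad h(z_{j+i})\leq H\quad(j\in J,\ 0\leq i\leq\delta).
\end{equation}
Then $r(\delta,e,J)\leq C_1M\delta^m$ for all $1\leq e\leq\theta^{m+1}$.
\end{proposition}

\begin{proof}
Write $r:=r(\delta,e,J)$. Let $k\geq1$ be an integer, to be chosen at the end, and suppose that $\min J\geq\log_2D+k$.

\smallskip
\emph{Step 1: the orbit is close to $M$ analytic graphs.}
Let $\iota$ be good and $g:=f_{\iota t}$. On $\OO$, the function $g(u)-u^d$ is a convergent power series with coefficients of absolute value at most $\rho$. Moreover, $p$ divides $\binom di$ for $0<i<d$, and $|p|\leq\rho$. So for $u,u'\in\OO$,
\begin{equation}\label{eq:contract}
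|g(u)-u^d|\leq\rho,\qquad|g(u)-g(u')|\leq\max\{|u-u'|^d,\ \rho|u-u'|\}.
\end{equation}
Let $\omega_j$ be the Teichm\"uller lift of the residue of $\iota z_j$, so that $\omega_{j+1}=\omega_j^d$. Both $\iota z$ and $\omega_0$ lie in $\Q_p(\iota K)$, which has degree at most $D$. Thus $|\iota z-\omega_0|\leq p^{-1/D}$. By \eqref{eq:contract},
\[|\iota z_{j+1}-\omega_{j+1}|\leq\max\{|\iota z_j-\omega_j|^d,\rho\},\]
so $|\iota z_j-\omega_j|\leq\rho$ once $j\geq\log_2D$. Also by \eqref{eq:contract}, $g$ contracts distances at most $\rho$ by a factor $\rho$. Hence, for $j\in J$ and $\omega:=\omega_{j-k}$,
\begin{equation}\label{eq:graph}
|\iota z_{j+i}-g^{k+i}(\omega)|\leq\rho^k\qquad\text{for all }i\geq0.
\end{equation}
By \eqref{eq:residues}, $\omega$ takes only $M$ values as $\iota$ and $j$ vary.

\smallskip
\emph{Step 2: linear algebra modulo $\rho^k$.}
For each of these $\omega$, the iterates $f_T^{k+i}(\omega)$ belong to $\OO[[T]]$. For a monomial $P\in\mathcal V(\delta,e)$, set
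\[P_\omega(T):=P\big(T,f_T^k(\omega),\dots,f_T^{k+\delta}(\omega)\big)\in\OO[[T]].\]
By \eqref{eq:graph}, $P(\iota x_j)$ equals $P_\omega(\iota t)$ up to an error at most $\rho^k$. As $\|\iota t\|\leq\rho$, we may also drop from $P_\omega$ all terms of degree at least $k$.

The monomials in $T$ of degree less than $k$ generate a free $\Z$-submodule of $\Q[S]$, of rank at most $C_Sk^m$ with $C_S$ depending only on $S$. Express the truncated series in a basis of this module. The basis elements take values in $\OO$ at $\iota t$. We thus find
\[\nu\leq C_SMk^m\]
vectors with entries in $\OO$, indexed by $\omega$ and by the basis, with the following property. For every good $\iota$ and every $j\in J$, the vector $(P(\iota x_j))_P$ is an $\OO$-linear combination of these $\nu$ vectors, plus an error of norm at most $\rho^k$.

\smallskip
\emph{Step 3: the product formula.}
Let $K'$ be a Galois closure of $K$. Consider the matrix $(P(\sigma x_j))$ whose rows are indexed by embeddings $\sigma:K\to K'$ and by $j\in J$, and whose columns are indexed by the monomials $P\in\mathcal V(\delta,e)$. Since $K\otimes_\Q K'\simeq (K')^D$, it has rank $r$. Choose a nonzero minor $\Delta$ of size $r$. For $\phi\in E_v(K')$, let $\Pi_\phi$ be the product, over the rows $(\sigma,j)$ of this minor, of
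\[\max\{1,\|\phi\sigma t\|\}^{e\delta}\prod_{i=0}^\delta\max\{1,|\phi\sigma z_{j+i}|\}^e.\]
By \eqref{eq:adm},
\[\frac1{[K':\Q]}\sum_v\sum_{\phi\in E_v(K')}\log\Pi_\phi\leq3eH\delta r.\]
We have $|\phi\Delta|\leq r!\,\Pi_\phi$ if $v=\infty$, and $|\phi\Delta|\leq\Pi_\phi$ otherwise.

For $v=p$, let $r_\phi$ be the number of rows of the minor for which $\phi\sigma$ is good. Decompose these rows as in Step 2, and expand by multilinearity. Every nonzero term contains at least $r_\phi-\nu$ error rows, so
\[|\phi\Delta|\leq\rho^{k(r_\phi-\nu)}\,\Pi_\phi.\]
By \eqref{eq:good}, the mean of $r_\phi$ over $E_p(K')$ is at least $\eta r$. The product formula now gives
\[k(\eta r-\nu)\,\eta\log p\leq r\,(3eH\delta+\log r)\leq C'\delta r\]
for a constant $C'$, because $r\leq(e\delta+1)^N(e+1)^{\delta+1}$.

Choose $k:=\lceil2C'\delta/(\eta^2\log p)\rceil$. Then $\eta r-\nu\leq\eta r/2$, so $r\leq2\eta^{-1}C_SMk^m$. The proposition follows for $C_1$ large enough.
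\end{proof}

\subsection{Degrees of subvarieties through the orbit}
Call an integer $\delta\geq1$ \emph{large} if $S$ is defined by equations of degree at most $\delta$ and
\[2^\delta>C_1D\delta^m.\]
There is a constant $C_2$ such that every integer $\delta\geq C_2\log2D$ is large.

\begin{definition}
A \emph{$(\delta,e,J)$-obstruction} is a closed subvariety $Y\subset\A^N\times\A^1$, defined and irreducible over $\Q$, which contains $x_j$ for some $j\in J$, and such that every element of $I(\delta,e,J)$ vanishes on $Y\cap U_\delta$.
\end{definition}

Obstructions always exist, since the Galois orbit of any $x_j$ with $j\in J$ is one. An obstruction remains one when $\delta$ or $e$ is decreased. We write $F^\ell Y$ for the Zariski closure of $F^\ell(Y\cap U_\ell)$.

\begin{lemma}\label{lm:shift}
Assume that $\{x_{j+\ell}\,;\,j\in J'\}\subset\{x_j\,;\,j\in J\}$. If $Y$ is a $(\delta+\ell,e,J')$-obstruction, then $F^\ell Y$ is a $(\delta,e,J)$-obstruction of the same dimension.
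\end{lemma}

\begin{proof}
The map $F^\ell$ has finite fibers on $U_\ell$ and sends $x_j$ to $x_{j+\ell}$. If $P\in I(\delta,e,J)$, then $P\circ F^\ell=P(T,X_\ell,\dots,X_{\ell+\delta})$ belongs to $I(\delta+\ell,e,J')$, so it vanishes on $Y$.
\end{proof}

\begin{proposition}\label{prop:degree}
Let $\delta$ be large, let $J$ satisfy \eqref{eq:adm}, and let $1\leq e\leq\theta^m$.
\begin{enumerate}
\item A $(\delta,e,J)$-obstruction does not contain the line $\{t\}\times\A^1$, and it has dimension at most $m$.
\item A $(\delta,e,J)$-obstruction $Y$ of dimension $s$ satisfies $\deg_\delta Y\geq M\delta^s$.
\item Assume that all $(\delta,e,J)$-obstructions have dimension at most $s$. If $Y_1,\dots,Y_k$ are distinct $(\delta,\theta e,J)$-obstructions of dimension $s$, then
\[\sum_{i=1}^k\deg_\delta Y_i\leq C_1M\delta^m.\]
In particular, $k\leq C_1\delta^{m-s}$.
\end{enumerate}
\end{proposition}

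\begin{proof}
(1) Restrict the monomials $\prod_{i<\delta}X_i^{\epsilon_i}$, with $\epsilon_i\in\{0,1\}$, to the line. Under a good embedding they reduce to the distinct powers $u^{\sum\epsilon_id^i}$, so they are linearly independent. If $I(\delta,e,J)$ vanished on the line, we would get $r(\delta,e,J)\geq2^\delta$, contrary to Proposition~\ref{prop:rank}.

The equations of $S$ belong to $I(\delta,e,J)$, so every obstruction lies in $S\times\A^1$. An obstruction of dimension $m+1$ would be of the form $S'\times\A^1$ with $t\in S'$, and would contain the line.

\smallskip
(2) Take the closure of $\varepsilon_\delta(Y\cap U_\delta)$ in $\p^N\times(\p^1)^{\delta+1}$ over $\Z_{(p)}$, and let $\widetilde W$ be its reduced fiber over $\overline{\mathbb F}_p$. By flatness, $\widetilde W$ has pure dimension $s$ and degree at most $\deg_\delta Y$. Consider the linear section $Z:=\widetilde W\cap\{T=0\}$. By \eqref{eq:chain}, its affine part lies in the irreducible curve
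\[\Gamma:=\{(0,\xi,\xi^d,\dots,\xi^{d^\delta})\ ;\ \xi\in\overline{\mathbb F}_p\}.\]
The variety $Y$ contains all conjugates of some $x_j$. By \eqref{eq:residues}, $Z$ therefore contains the $M$ points of $\Gamma$ with $\xi\in R$.

If $\Gamma\subset Z$, the closure of $\Gamma$ is a component of $Z$. Its degree is at least $d^\delta\geq M\delta^s$, and Lemma~\ref{lm:bezout}(1) concludes.

Otherwise the $M$ points are isolated in $Z$. They are then isolated in $\widetilde W\cap\{l_1=\dots=l_s=0\}$ for $s$ general linear forms $l_i$ in $T$. The polynomials $l_i^\delta$ define hyperplanes of our embedding, and these meet $\widetilde W$ with multiplicity at least $\delta^s$ at each of the $M$ points. Lemma~\ref{lm:bezout}(1) concludes again.

\smallskip
(3) Let $\mathcal B\subset U_\delta$ be the common zero set of $I(\delta,e,J)$. By the assumption on dimensions, each $Y_i\cap U_\delta$ is a component of $\mathcal B$. Choose $N+1-s$ general elements of $I(\delta,e,J)$. Outside $\mathcal B$, their common zero set in $U_\delta$ has dimension at most $s$. So each $Y_i\cap U_\delta$ is also a component of this zero set.

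Let $W\subset\A^{N+\delta+1}$ be the closure of $\bigcup_i\varepsilon_\delta(Y_i\cap U_\delta)$. It is a union of components of the variety defined by the chosen polynomials together with the $\delta$ equations \eqref{eq:chain}. Add $s$ general elements of $\mathcal V(\delta,1)\otimes\C$. We obtain $N+\delta+1$ equations in as many variables. By Bertini's theorem, they have $\sum_i\deg_\delta Y_i$ distinct isolated solutions on $W$.

The degrees of these equations in $T$ add up to at most $\delta+(N+1)e\delta\leq\theta e\delta$. Each $X_i$ occurs in at most two of the equations \eqref{eq:chain}, so the degrees in $X_i$ add up to at most $d+1+(N+1)e\leq\theta e$. By Lemma~\ref{lm:interp}, $\mathcal V(\delta,\theta e)\otimes\C$ maps onto the space of functions on these solutions. Since $I(\delta,\theta e,J)$ vanishes on $W$, we get
\[\sum_i\deg_\delta Y_i\leq r(\delta,\theta e,J)\leq C_1M\delta^m.\]
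The bound on $k$ follows from (2).
\end{proof}

\section{A Lehmer bound in families}\label{sec:family}

In the next statement, $D$ accounts for the map as well as for the point.

\begin{theorem}\label{tm:family}
Let $S,m,\eta$ be as in Section~\ref{sec:prelim}, and let $H_0>0$. There is $C>0$ with the following property. Let $K$ be a number field of degree $D$. Let $t\in S(K)$ and $z\in K$ satisfy $h(t)\leq H_0$ and \eqref{eq:good}. If $z$ is not preperiodic for $f_t$, then
\[\hat h_{f_t}(z)\geq\exp\big(-C(\log2D)^{m!}\big).\]
\end{theorem}

\begin{proof}
By \eqref{eq:CS}, there is $H\geq\max\{1,H_0\}$, depending only on $d$ and $H_0$, such that $\hat h_{f_t}(u)\leq1$ implies $h(u)\leq H$. We use Section~\ref{sec:prelim} with this $H$.

Set $\delta_m:=\lceil C_2\log2D\rceil$ and, for $s=m,m-1,\dots,0$,
\[L_s:=\lceil C_1\delta_s^{m-s}\rceil,\qquad\delta_{s-1}:=\delta_s+L_s.\]
Let $j_0:=\lceil\log_2D+C_1\delta_0\rceil$. For $-1\leq s\leq m$, set
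\[e_s:=\theta^{m-s},\qquad J_s:=\{j_0,j_0+1,\dots,j_0+L_0+\dots+L_s\},\]
so that $J_{-1}=\{j_0\}$. Finally, let $n:=\max J_m+\delta_0$. As $\delta_{s-1}=O(\delta_s^{\max\{1,m-s\}})$, we have $n=O((\log2D)^{m!})$. It therefore suffices to prove that $\hat h_{f_t}(z)>d^{-n}$.

Suppose not. Then $h(z_j)\leq H$ for all $j\leq n$, so $(\delta_s,J_s)$ satisfies \eqref{eq:adm} for $0\leq s\leq m$. We show by descending induction on $s$ that
\[\text{every $(\delta_s,e_s,J_s)$-obstruction has dimension at most $s$.}\tag{$*_s$}\]
Since obstructions exist, $(*_{-1})$ is the desired contradiction.

Proposition~\ref{prop:degree}(1) gives $(*_m)$. Assume $(*_s)$ for some $s\geq0$. Let $Y$ be a $(\delta_{s-1},e_{s-1},J_{s-1})$-obstruction of dimension at least $s$, containing $x_j$. By Lemma~\ref{lm:shift}, the varieties $F^\ell Y$ with $0\leq\ell\leq L_s$ are $(\delta_s,\theta e_s,J_s)$-obstructions. By $(*_s)$, they have dimension exactly $s$.

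Since $L_s+1>C_1\delta_s^{m-s}$, Proposition~\ref{prop:degree}(3) shows that two of them coincide, say $F^\ell Y=F^{\ell+k}Y$ with $k\geq1$. Then $F^\ell Y$ contains $x_{j+\ell+ik}$ for all $i\geq0$. As $z$ is not preperiodic, these are infinitely many points of $\{t\}\times\A^1$. So $F^\ell Y$ contains this line, contrary to Proposition~\ref{prop:degree}(1). This proves $(*_{s-1})$.
\end{proof}

\section{Lower bounds for the critical height}\label{sec:crit}

It remains to show that a small critical height forces \eqref{eq:good}. In the normal forms used below, each conjugacy class has boundedly many representatives. A representative and its critical points are therefore defined over an extension of bounded degree of the field of $[f]$. We call this extension $K$ and still write $D$ for its degree, which only affects the constants.

Given $V$ as in Theorem~\ref{tm:main}, we let $S\subset\A^N$ be the Zariski closure over $\Q$ of the set of normal forms of the classes in $V$. It has dimension at most $m$.

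\subsection{Polynomials}
Every polynomial of degree $d$ is conjugate to one of the form
\begin{equation}\label{eq:normal}
f_t(u)=u^d+a_{d-1}u^{d-1}+\dots+a_1u.
\end{equation}
This form is obtained from a monic centered one by translating a fixed point to $0$. So by Theorem~\ref{tm:ingram}, $h(t)$ is bounded when $\hc(f_t)\leq1$. Let $c_0,\dots,c_{d-2}\in K$ be the finite critical points. The next lemma is Epstein's integrality argument \cite{Ep}.

\begin{lemma}\label{lm:epstein}
If $\hc(f_t)<D^{-2}\log p$, then every $\iota\in E_p(K)$ satisfies $\|\iota t\|\leq p^{-1}$ and $|\iota c_i|\leq1$ for all $i$.
\end{lemma}

\begin{proof}
Let $\varrho:=\max_i|\iota c_i|$. From $f_t'=d\prod_i(u-c_i)$ we get $a_j=\pm\frac dj\sigma_{d-j}(c_0,\dots,c_{d-2})$, where $\sigma_k$ is the $k$-th elementary symmetric function. Since $d$ is a power of $p$, this gives $|\iota a_j|\leq p^{-1}\varrho^{d-j}$. It thus suffices to prove $\varrho\leq1$.

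If $\varrho>1$, then $\varrho\geq p^{1/D}$, and $|f_{\iota t}(u)|=|u|^d$ for $|u|\geq\varrho$. Some critical point then has escape rate $\log\varrho$ at $\iota$, so $\hc(f_t)\geq D^{-2}\log p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main} for $\mathcal P_d$]
We may assume $\hc(f_t)<D^{-2}\log2$. Let $z$ be a critical point that is not preperiodic. By Lemma~\ref{lm:epstein}, \eqref{eq:good} holds with $\eta=1$. As $\hc(f_t)\geq\hat h_{f_t}(z)$, Theorem~\ref{tm:family} concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:mandel}]
The first part is Theorem~\ref{tm:main} for the unicritical curve.

For the second, recall that if $p_c$ is postcritically finite, then all conjugates of $c$ lie in $\Mand_d$, where the critical orbit is bounded by $2$. Conversely, suppose $|p_{c'}^n(0)|\leq2$. Then $|c'|\leq2$, since otherwise $|p_{c'}^n(0)|\geq|c'|>2$. It follows that
\[\max\{2,|p_{c'}(u)|\}\leq2\max\{2,|u|\}^d\qquad\text{for all }u\in\C,\]
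whence $g_{\Mand_d}(c')\leq d^{1-n}\log4$. If $c$ is an algebraic integer and this holds for all its conjugates, then $h_{\Mand_d}(c)\leq d^{1-n}\log4$. After increasing $C$, the first part shows that $p_c$ is postcritically finite.
\end{proof}

\subsection{Quadratic rational maps}
With the exception of the class of $u+1/u$, which we may ignore, every quadratic rational map has two distinct fixed points (see \cite{Mi}). It is then conjugate to
\[f_{a,b}(u):=\frac{u^2+au}{bu+1},\qquad ab\neq1.\]
This is $f_t$ with $t=(0,a,b)$. The numbers $a$ and $b$ are the multipliers at $0$ and $\infty$, so $h(t)$ is bounded when $\hc\leq1$. Conjugation by $1/u$ exchanges $a$ and $b$.

Let $f$ be a quadratic map over $\Qb_v$, with homogeneous lift $\tilde f$ and escape rate $G:=\lim2^{-n}\log\|\tilde f^n\|$. Factor $\frac12\det D\tilde f(Z)=(Z\wedge\tilde c_1)(Z\wedge\tilde c_2)$ and set
\[\chi(f):=G(\tilde c_1)+G(\tilde c_2)-\log|\operatorname{Res}\tilde f|.\]
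This number is unchanged when $\tilde f$ is multiplied by a scalar or conjugated by an element of $\mathrm{SL}_2$. So it depends only on the conjugacy class of $f$. For $f$ over $K$, the local decomposition of $\hat h_f$ and the product formula give
\begin{equation}\label{eq:sum}
\hc(f)=\frac1D\sum_v\sum_{\iota\in E_v(K)}\chi(\iota f).
\end{equation}
For $v=\infty$, DeMarco's formula \cite{DM} says that $\chi(f)$ is the Lyapunov exponent of the measure of maximal entropy. That entropy is $\log2$ by \cite{Ly}, so Ruelle's inequality gives
\begin{equation}\label{eq:ruelle}
\chi(f)\geq\tfrac12\log2.
\end{equation}

\begin{lemma}\label{lm:lyap}
At a finite place, $\chi(f_{a,b})\geq\min\big\{0,\log\max\{|a|,|b|,|2|\}\big\}$.
\end{lemma}

\begin{proof}
Suppose first that $|a|,|b|<1$, and take $\tilde f(x,y)=(x^2+axy,\,bxy+y^2)$. Its resultant is a unit, $G=\log\|\cdot\|$, and $\frac12\det D\tilde f=bx^2+2xy+ay^2$. Gauss's lemma gives $\chi=\log\max\{|a|,|b|,|2|\}$.

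Otherwise, let $\lambda,\lambda',\lambda''$ be the fixed point multipliers, with $|\lambda|$ maximal. Then $|\lambda|\geq1$, and the map is conjugate to $\lambda^{-1}(u+\beta+1/u)$ for some $\beta$. The other fixed points are $u=1/w$ with $w^2+\beta w+1-\lambda=0$, and their multipliers are $(1-w^2)/\lambda$. Hence
\[\beta^2=4-2\lambda-\lambda(\lambda'+\lambda''),\]
and $|\beta|\leq|\lambda|$.

Take $\tilde f(x,y)=(x^2+\beta xy+y^2,\,\lambda xy)$. If $|\lambda xy|<\|(x,y)\|^2$, then $|x|\neq|y|$ and $|\beta xy|<\|(x,y)\|^2$, so the first coordinate has absolute value $\|(x,y)\|^2$. Thus $\|\tilde f(Z)\|\geq\|Z\|^2$ for all $Z$, and $G\geq\log\|\cdot\|$. Since $\frac12\det D\tilde f=\lambda(x^2-y^2)$ and $|\operatorname{Res}\tilde f|=|\lambda|^2$, we get
\begin{align*}
\chi&=G(1,1)+G(-1,1)-\log|\lambda|\\
&=\tfrac12G(2+\beta,\lambda)+\tfrac12G(2-\beta,-\lambda)-\log|\lambda|\geq0.\qedhere
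\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:main} for $\mathcal M_2$]
We may assume $\hc(f_{a,b})\leq\frac1{16}\log2$. By Lemma~\ref{lm:lyap}, odd primes contribute nonnegatively to \eqref{eq:sum}. By \eqref{eq:ruelle}, the mean of $\chi(\iota f_{a,b})$ over $E_2(K)$ is then at most $-\frac7{16}\log2$.

Let $\tau$ be the proportion of $\iota\in E_2(K)$ with $\|\iota t\|\leq2^{-1/4}$. Lemma~\ref{lm:lyap} gives $\chi\geq-\log2$ for these embeddings, and $\chi\geq-\frac14\log2$ for the others. So $\tau+\frac14(1-\tau)\geq\frac7{16}$, that is, $\tau\geq\frac14$.

Let $z$ be a critical point that is not preperiodic; in particular $z\neq0,\infty$. After conjugating by $1/u$ if necessary, at least half of these $\tau D$ embeddings satisfy $|\iota z|\leq1$. Hence \eqref{eq:good} holds with $\eta=\frac18$, and Theorem~\ref{tm:family} concludes.
\end{proof}

\section{Galois orbits of postcritically finite hyperbolic polynomials}\label{sec:galois}

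We now prove Theorem~\ref{tm:galois}. Write $f=f_t$ as in \eqref{eq:normal}, with $c_i\in K$ of exact period $n_i$. We apply Section~\ref{sec:prelim} with $z=c_0$ and $m=d-1$, where $S\simeq\A^m$ is the space of all polynomials \eqref{eq:normal}. By Lemma~\ref{lm:epstein}, we may take $\eta=1$. By Theorem~\ref{tm:ingram} and \eqref{eq:CS}, the heights of $t$ and of all the $z_j$ are bounded by some $H$ depending only on $d$.

We let $J$ consist of $n_0$ consecutive integers. The set $\{x_j\,;\,j\in J\}$ is the whole cycle, whichever integers we choose. So we may always assume \eqref{eq:adm}, and Lemma~\ref{lm:shift} applies with $J'=J$.

The orbit is now finite, so the last step in the proof of Theorem~\ref{tm:family} fails. The next two lemmas replace it.

\subsection{Invariant hypersurfaces}
Let $\Phi_n^*$ be the $n$-th dynatomic polynomial of a polynomial map. It has degree $\sum_{k|n}\mu(n/k)d^k\geq d^n/2$. For the map $p_c$, it is irreducible over $\C(c)$; see \cite{Mo,GO}.

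\begin{lemma}\label{lm:hyper}
Let $Y\subset S\times\A^1$ be a $\Q$-irreducible hypersurface which contains some $x_j$ but not the line $\{t\}\times\A^1$. If $F^kY=Y$ for some $k\geq1$, then $\deg_\delta Y\geq\frac12d^{n_0-1}\delta^m$.
\end{lemma}

\begin{proof}
An irreducible equation $Q(T,u)$ of $Y$ has degree $\nu\geq1$ in $u$. The map $f_T^k$ sends the finite set of roots of $Q$ over $\Q(T)$ into itself, so one of these roots is periodic. Hence $Q$ divides some dynatomic polynomial $\Phi_n^*$ of $f_T$, and we may take $Q$ monic in $u$. Since $x_j\in Y$, we have $n\geq n_0$.

Specialize to $f_T(u)=(u+\alpha)^d-\alpha^d$, with $\alpha$ an indeterminate. This map is conjugate by a translation to $p_c$, where $c=\alpha-\alpha^d$. As $[\C(\alpha):\C(c)]=d$, every nonconstant factor of $\Phi_n^*$ over $\C(\alpha)$ has degree at least $d^{n-1}/2$. So $\nu\geq d^{n_0-1}/2$.

Finally, $Y\to S$ has degree $\nu$. The hyperplane class of our embedding is $\delta$ times that of $\p^N$ plus a nef class, so $\deg_\delta Y\geq\nu\delta^m$.
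\end{proof}

\subsection{Grids of Frobenius conjugates}

\begin{lemma}\label{lm:grid}
Let $\delta$ be large, let $\lambda\geq2$ be an integer, and assume $L:=\lambda\delta\leq\min_iq_i$. Let $Y\subset S\times\A^1$ be defined over $\Q$ and of pure dimension $s$. If $Y$ contains $x_j,\dots,x_{j+L-1}$, then
\[ML^m\leq(m\lambda+1)^s\deg_\delta Y.\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:bezout}(2), it suffices to find $ML^m$ elements of $\mathcal V(\delta,m\lambda)\otimes\Qb_p$ that are linearly independent on $Y$. Since all $q_i\geq2$, the periods $n_i$ are pairwise distinct.

Let $\phi\in\operatorname{Gal}(\Qb_p/\Q_p)$ induce $\xi\mapsto\xi^d$ on residues. For $b=(b_0,\dots,b_{m-1})\in\{0,\dots,L-1\}^m$, set
\[k(b):=b_0+\sum_{i\geq1}b_i\operatorname{lcm}(n_0,\dots,n_{i-1}).\]
Fix $\xi\in R$. By \eqref{eq:residues}, we can choose $\iota\in E_p(K)$ such that $\iota z_j$ has residue $\xi$. Define
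\[y_{\xi,b}:=\phi^{-k(b)}\iota(x_{j+b_0})\in Y(\Qb_p).\]
By \eqref{eq:contract}, $f_{\iota t}$ strictly decreases distances inside a residue class of $\OO$. So a residue class contains at most one periodic point, and the residue of $\iota c_i$ has exact period $n_i$ under $\phi$. Since $k(b)\equiv b_0$ modulo $n_0$, the last coordinate of $y_{\xi,b}$ has residue $\xi$.

Let $\gamma_i(b)$ be the residue of $\phi^{-k(b)}\iota c_i$. It depends only on $b_0,\dots,b_i$. For fixed $b_0,\dots,b_{i-1}$, it takes $L$ distinct values as $b_i$ varies, because $q_i\geq L$. Moreover, $\gamma_i(b)\neq\gamma_{i'}(b')$ whenever $i\neq i'$, because the periods differ. Writing $[\gamma]$ for the Teichm\"uller lift, put
\[\Lambda_{\xi,b}(T):=\prod_{i=0}^{m-1}\ \prod_{\substack{0\leq\beta<L\\ \beta\neq b_i}}\frac1d\,f_T'\big([\gamma_i(b_0,\dots,b_{i-1},\beta)]\big).\]
This polynomial has degree at most $mL=m\lambda\delta$ in $T$. Recall that $\frac1df_T'(u)$ is the monic polynomial whose roots are the critical points. Hence $\Lambda_{\xi,b}$ takes values in $\OO$ at all the points $y_{\xi',b'}$, and it is a unit at $y_{\xi,b}$. If $b'\neq b$, it is not a unit at $y_{\xi,b'}$: consider the factor where $i$ is the first index with $b_i'\neq b_i$, and $\beta=b_i'$.

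Next, take the polynomial over $\overline{\mathbb F}_p$ of degree less than $M$ which equals $1$ at $\xi$ and $0$ on $R\setminus\{\xi\}$. Since $M\leq d^\delta$, we may write its exponents in base $d$, replace $u^{d^i}$ by $X_i$, and lift the coefficients. This gives $\Theta_\xi\in\OO[X_0,\dots,X_{\delta-1}]$, of degree at most $d-1=m$ in each variable.

The products $\Theta_\xi\Lambda_{\xi,b}$ lie in $\mathcal V(\delta,m\lambda)\otimes\Qb_p$. The matrix of their values at the points $y_{\xi',b'}$ has entries in $\OO$, and its reduction is diagonal and invertible.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:galois}}
Fix an integer $\lambda>C_1(2m)^m$. Set $\delta_m:=\lceil C_2\log2D\rceil$, $\delta_{s-1}:=(1+\lambda)\delta_s$ and $e_s:=\theta^{m-s}$. As $\lambda\delta_0=O(\log2D)$, it suffices to derive a contradiction from $\min_iq_i\geq\lambda\delta_0$.

As before, we show by descending induction that every $(\delta_s,e_s,J)$-obstruction has dimension at most $s$. This is absurd for $s=-1$. It holds for $s=m$ by Proposition~\ref{prop:degree}(1).

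Assume it for some $s\geq0$, and write $\delta:=\delta_s$ and $L:=\lambda\delta$. Let $Y$ be a $(\delta_{s-1},e_{s-1},J)$-obstruction of dimension at least $s$. By Lemma~\ref{lm:shift}, the varieties $F^\ell Y$ with $0\leq\ell\leq L$ are $(\delta,\theta e_s,J)$-obstructions, hence of dimension exactly $s$. By Proposition~\ref{prop:degree}(3), their union $Y^*$ satisfies
\[\deg_\delta Y^*\leq C_1M\delta^m.\]

If $s<m$, Lemma~\ref{lm:grid} applied to $Y^*$ gives $\lambda^m\leq C_1(2m\lambda)^{m-1}$. This contradicts the choice of $\lambda$.

If $s=m$, at most $C_1$ of the $F^\ell Y$ are distinct, so one of them is invariant under an iterate of $F$. By Proposition~\ref{prop:degree}(1), Lemma~\ref{lm:hyper} applies to it, and gives
\[\tfrac12d^{n_0-1}\leq C_1M<2^\delta.\]
This is impossible, since $n_0\geq\lambda\delta\geq\delta+2$. The induction is complete.\qed

\section{Galois orbits of parametric preimages}\label{sec:preim}

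We use the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite[Th\'eor\`eme 3]{FRL}, for the adelic measure that they attach to $\Mand_d$. For $c\in\Qb$ of degree $D$ and $\varphi\in\mathcal C^1_c(\C)$, it states that
\begin{equation}\label{eq:FRL}
\Big|\frac1D\sum_{c'}\varphi(c')-\int\varphi\,\mu_{\Mand_d}\Big|\leq C(d)\Big(h_{\Mand_d}(c)+\frac{\log2D}{D}\Big)^{1/2}\|\varphi\|_{\mathcal C^1}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:preim}]
Assume $p_c^n(0)=z$. Then $|c|\leq\max\{2,|z|\}$ at archimedean places, and $|c|\leq\max\{1,|z|\}$ at the others. So $h(c)\leq h(z)+\log2$. By \eqref{eq:CS},
\[h_{\Mand_d}(c)=d^{1-n}\,\hat h_{p_c}(z)\leq C'd^{-n},\]
where $C'$ depends only on $d$ and $z$. Since $p_c$ is not postcritically finite, Theorem~\ref{tm:mandel} gives $(2D)^C\geq d^n/C'$. This is the bound on $D$. Both terms on the right of \eqref{eq:FRL} are therefore exponentially small in $n$.
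\end{proof}

\end{document}
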